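\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\XX{\mathfrak X}
\newcommand\dd{\mathfrak d}
\newcommand\CC{\mathcal C}
\newcommand\ZZ{\mathcal Z}
\newcommand\TT{\mathcal T}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Lipschitz equisingularity of complex surfaces]{Lipschitz equisingularity of complex surfaces in any embedding dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

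\begin{abstract}
Neumann and Pichon showed that a family of normal surface singularities in $\C^3$ is Lipschitz trivial exactly when its outer Lipschitz geometry is constant, and exactly when its discriminant curve is equisingular. We prove the corresponding theorem for reduced surface germs with arbitrary singularities in any $\C^N$. The discriminant curve has to be replaced by a discriminant ideal, taken up to integral closure. Examples show that neither the discriminant curve nor the generic projection to $\C^3$ gives a correct criterion. The trivializations we construct have holomorphic leaves and extend to the ambient space.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to decide when a family of complex surface germs is Lipschitz trivial, with no assumption on its singularities or its embedding dimension. The answer is given by an ideal in two variables, and half of the work is to show that this ideal can be read from the metric. The metric is always the outer one, induced by the distance of $\C^N$.

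\subsection*{Equisingularity}
For curves the question was settled by Pham and Teissier \cite{PT} and by Brian\c con, Galligo and Granger \cite{BGG}. The embedding dimension causes no trouble there, because a generic projection of a curve to $\C^2$ is bilipschitz onto its image.

For families of normal surfaces in $\C^3$, Neumann and Pichon \cite[Theorem 1.1]{NP} proved that Zariski equisingularity, constant Lipschitz geometry and semi-analytic Lipschitz triviality are equivalent. Parusi\'nski and P\u aunescu \cite{PP1} showed that generic Zariski equisingularity in $\C^3$ gives a Lipschitz stratification, and hence ambient triviality, even for non-isolated singularities. More recently they characterized it by numerical invariants of the fibers \cite{PP2}. Outside $\C^3$ one has a necessary condition: the Lipschitz geometry of a normal surface determines the topology of its discriminant curve \cite[Theorem 1.2]{NP}. But a surface in $\C^N$ does not in general project bilipschitzly to $\C^3$, so the theory does not reduce to hypersurfaces.

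Let $(Y,0)$ be a smooth germ with coordinate $t$. By a \emph{family of surfaces} we mean a reduced germ $(\XX,0)\subset\C^N\times Y$, $N\ge3$, of pure dimension $\dim Y+2$ and containing $\{0\}\times Y$, whose fiber over $0$ is two-dimensional and generically reduced. We write $X_t$ for the reduced fiber over $t$. The family has \emph{constant Lipschitz geometry} if the germs $(X_t,0)$ and $(X_0,0)$ are bilipschitz homeomorphic for all small $t$. No uniformity in $t$ is required.

Let $(X,0)\subset\C^N$ be a reduced germ of pure dimension $2$ and multiplicity $m$. Let $\ell=(x,y)$ be a linear projection whose kernel meets the tangent cone only at $0$, and let $P_1,\dots,P_m$ be the points of $X$ over a general point of $\C^2$. For every linear form $\lambda$, the product $D_\lambda=\prod_{a\ne b}\lambda(P_a-P_b)$ belongs to $\C\{x,y\}$. The \emph{discriminant ideal} $\dd=\dd(X,\ell)$ is the ideal generated by all the $D_\lambda$. If $|\dd|$ denotes the maximum of the moduli of a finite set of generators, then
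\begin{equation}\label{eq:norm}
|\dd|\asymp\prod_{a\ne b}|P_a-P_b| .
\end{equation}
For $N=3$ this ideal is generated by the usual discriminant. For $N>3$ it need not be principal. In Section \ref{sec:tree} we define the \emph{type} of an ideal. It depends only on the integral closure, and for a principal ideal it is the embedded topological type of the divisor.

\begin{theorem}\label{th:main}
For a family of surfaces $\XX\subset\C^N\times Y$ the following conditions are equivalent.
\begin{enumerate}
\item The discriminant ideal of a general projection of $(X_t,0)$ has a type independent of $t$.
\item $\XX$ has constant Lipschitz geometry.
\item There is a germ of a semi-analytic bilipschitz homeomorphism $X_0\times Y\to\XX$ of the form $(P,t)\mapsto(\Psi_t(P),t)$, with $\Psi_t(0)=0$.
\item There is such a homeomorphism for which $\Psi_0=\mathrm{id}$, each map $t\mapsto\Psi_t(P)$ is holomorphic, and
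\begin{equation}\label{eq:mixed}
\bigl|(\Psi_t-\Psi_{t'})(P)-(\Psi_t-\Psi_{t'})(P')\bigr|\le C\,|t-t'|\,|P-P'| .
\end{equation}
It extends to a subanalytic bilipschitz homeomorphism of $(\C^N\times Y,0)$ preserving $t$.
\end{enumerate}
\end{theorem}

For $N=3$, condition (1) is generic Zariski equisingularity (Remark \ref{rk:zariski}), so the theorem of Neumann and Pichon is a special case. The special fiber must be generically reduced, as $z^2=tx$ in $\C^3\times\C$ shows. Purity of dimension is not essential:

\begin{corollary}\label{cor:all}
Let $\XX\subset\C^N\times Y$ be a flat deformation, containing $\{0\}\times Y$, of any reduced germ of dimension at most $2$. If its Lipschitz geometry is constant, then it is trivialized by an ambient subanalytic bilipschitz homeomorphism.
\end{corollary}

The two obvious substitutes for (1) both fail. Section \ref{sec:examples} gives a family of normal surfaces in $\C^4$ whose discriminant curves are equisingular and whose Lipschitz geometry is not constant. It also shows that Zariski equisingularity of the generic projection to $\C^3$ is neither sufficient nor necessary. Nothing is claimed here for fibers of dimension greater than $2$.

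\subsection*{Invariants from Lipschitz geometry}
The implication (2)$\Rightarrow$(1) follows from a statement about a single germ.

\begin{theorem}\label{th:invariant}
The outer Lipschitz geometry of a reduced germ of pure dimension $2$ determines the type of the discriminant ideal of a general projection.
\end{theorem}

In particular this type does not depend on the general projection. It determines the topology of the curve of zeros of $\dd$, so the theorem extends \cite[Theorem 1.2(5)]{NP}.

Several ideas come from \cite{BNP,NP}: carrousels, polar wedges, the exploration of a surface by small balls, and the lifting of a trivialization of the plane with control of vertical distances. Valuations have been used in Lipschitz geometry in \cite{BFP,HY}. Other debts are noted where they arise.

Part 1 treats ideals in the plane, and Part 2 computes the discriminant ideal from the rescalings of the surface. Part 3 proves Theorem \ref{th:invariant}. Part 4 proves Theorem \ref{th:main} and its corollary, and ends with the examples.

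\subsection*{Notation}
We write $f\lesssim g$ for $f=O(g)$, $f\asymp g$ for $f\lesssim g\lesssim f$, and $f\ll g$ for $f=o(g)$. Let $K$ be the field of convergent Puiseux series in $x$, with valuation $v$ such that $v(x)=1$. We put $x=u^n$ and replace $n$ by a multiple whenever necessary. \emph{Conjugation} multiplies $u$ by an $n$th root of unity. A \emph{rate} is a rational number $q\ge1$, and $|x|^\infty=0$.

\section*{\bf Part 1: The carrousel of an ideal}

\section{The carrousel tree}\label{sec:tree}

Let $\dd=(g_1,\dots,g_r)\subset\C\{x,y\}$ be a non-zero ideal of order $d$. Assume that it is \emph{transverse}, meaning that its restriction to $x=0$ also has order $d$. For a rate $q$ and $c\in K$ with $v(c)\ge1$, consider the disc $\Omega(c,q)=\{y\in K: v(y-c)>q\}$. Write
\[
g_k(x,c+x^q\eta)=x^{e}\bigl(R_k(\eta)+O(u)\bigr),
\]
where $e=e_c(q)$ is the same for all $k$ and the polynomials $R_k$ are not all zero. The \emph{mass} of $\Omega(c,q)$ is $\mu=\min_k\ord_{\eta=0}R_k$. More generally, the mass of $\Omega(c+ax^q,q)$ is the multiplicity of $a$ as a root of $\gcd(R_k)$.

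By the Newton polygon, $e_c$ is concave and piecewise linear, with finitely many rational corners. Its right slope at $q$ is $\mu$ and its left slope is $\max_k\deg R_k$. So masses depend only on the integral closure of $\dd$, that is, on $|\dd|$ up to $\asymp$. A disc of positive mass contains a root of some $g_k$.

\begin{definition}
The \emph{carrousel tree} of $\dd$ is the set of discs of positive mass, ordered by inclusion and weighted by rate and mass. The \emph{type} of $\dd$ consists of $d$ and the isomorphism class of this tree.
\end{definition}

For a principal ideal the mass of a disc is the number of roots in it. We then recover the tree of Kuo and Lu \cite{KL}, which is equivalent to the topological type of the divisor \cite{Pa}. In general a branch of the tree may stop at a finite rate. For example, the tree of $(y,x^k)$ consists of the discs $\Omega(0,q)$ with $q<k$.

\section{Families of constant type}

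Equisingular families of plane ideals were studied by means of blow-ups in \cite{Ri,NV}. We need a form of Puiseux's theorem with parameters for them. Call $T\subset Y$ \emph{Zariski dense} if its germ at $0$ lies in no proper analytic subgerm.

\begin{proposition}\label{prop:puiseux}
Let $\dd\subset\C\{x,y,t\}$ be an ideal, with restrictions $\dd_t\subset\C\{x,y\}$. Suppose that $\dd_0$ and the $\dd_t$, for $t$ in a Zariski dense set $T$, are transverse and have the same type. Then there is a finite non-empty set of series $c_i\in x\,\C\{u,t\}$, stable under conjugation, such that:
\begin{enumerate}
\item for $i\ne j$, the difference $c_i-c_j$ is a power of $u$ times a unit;
\item $|\dd|$ is, up to $\asymp$, a product of factors $|y-c_i|+|x|^q$ with $1\le q\le\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $1=q_0<\dots<q_l<q_{l+1}=\infty$ so that over each interval $[q_i,q_{i+1})$ the tree is a disjoint union of chains of constant mass. Replace the generators $g_k$ by general linear combinations. Then every $g_k(0,y,0)$ has order $d$. Moreover, at each of the finitely many discs of the tree of $\dd_0$ whose rate is some $q_i$, every $R_k$ vanishes to order exactly the mass.

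A \emph{chart of level $i$} is a series $c\in x\,\C\{u,t\}$ together with an integer $\mu$ such that
\[
g_k(x,c+x^{q_i}\eta,t)=x^e\bigl(R_k(\eta,t)+O(u)\bigr),
\]
where each $R_k$ has degree $\mu$ in $\eta$ and a unit as leading coefficient. We construct finitely many charts of each level, with the following property. For $t=0$ and for small $t\in T$, the sets $\{v(y-c)\ge q_i\}$ are disjoint and contain all the discs of rate $q_i$ and positive mass. We have $g_k\in(x,y)^d$ for $t\in T$, hence for all $t$. So at level $0$ the single chart $(0,d)$ will do.

Suppose level $i$ is constructed. In each chart let $G(\eta,t)$ be the monic greatest common divisor of the $R_k$ in $\C\{t\}[\eta]$. For $t$ outside a proper analytic set, $G(\cdot,t)$ is the greatest common divisor of the $R_k(\cdot,t)$. At $t=0$ it divides that of the $R_k(\cdot,0)$. The total mass at rate $q_i$ is the same for $t=0$ as for $t\in T$, so $G(\cdot,0)=\gcd R_k(\cdot,0)$ in every chart. The number of discs is also the same, so no roots of $G$ merge at $t=0$. Therefore
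\[
G=\prod_j(\eta-a_j(t))^{\mu_j},
\]
with the $a_j$ holomorphic and the $a_j(0)$ distinct.

Fix $j$. Let $W_k(u,\eta,t)$ be the Weierstrass polynomial of $x^{-e}g_k$ at $(0,a_j(0),0)$. It has degree $\mu_j$ and reduces to $(\eta-a_j(t))^{\mu_j}$ at $u=0$. Let $b(u,t)$ be the mean of the roots of $W_1$. For small $t\in T$, the disc given by $a_j(t)$ begins a chain of mass $\mu_j$, along which the order of $\dd_t$ grows with slope $\mu_j$. The order of each $g_k$ starts from the same value, is never smaller than that of $\dd_t$, and has slope at most $\mu_j$. So its slope is $\mu_j$, and all the roots of all the $W_k$ lie in every disc of the chain. Hence the coefficient of $(\eta-b)^{\mu_j-h}$ in $W_k$, for $h\ge1$, is divisible by $x^{h(q_{i+1}-q_i)}$. This holds for $t\in T$, so it holds identically.

Thus the pairs $(c+x^{q_i}b,\mu_j)$ are charts of level $i+1$ with the required property. For $i=l$ we obtain $W_k=(\eta-b)^{\mu_j}$. We then regard these pairs as charts of level $l+1$, with $G=1$.

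We claim that
\[
|\dd|\asymp\prod\bigl(|y-c|+|x|^{q_i}\bigr)^{\mu-\deg G},
\]
the product being over the charts of all levels. The exponents of a chart and of all its descendants add up to its $\mu$. Take $M$ large and $\epsilon$ small. For $|y|\ge M|x|$ both sides are $\asymp|y|^d$. In a chart, where $|\eta|\le M$ and all $|\eta-a_j(0)|\ge\epsilon$, both are comparable to a power of $|x|$. Where $M|x|^{q_{i+1}-q_i}\le|\eta-b|\le2\epsilon$, both are comparable to a power of $|x|$ times $|\eta-b|^{\mu_j}$. These regions cover a neighbourhood of $0$ and consecutive ones meet, so the powers of $|x|$ agree. This proves the claim.

Take for the series $c_i$ the centers of the charts with $G=1$. Two of these charts descend from different roots $a_j$ of one chart, which gives (1). In the product we may replace each center by that of a descendant with $G=1$, which gives (2). The construction commutes with conjugation.
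\end{proof}

\section*{\bf Part 2: The rescalings of a surface germ}

\section{Plain and special balls}

Let $(X,0)\subset\C^N$ be reduced, of pure dimension $2$ and multiplicity $m$. Let $x$ be an \emph{admissible} linear form, that is, one which vanishes on no component of the tangent cone. Write $\C^N=\C\times V$ with $V=\ker x$, and put
\[
\CC=\{p\in V\otimes K: v(p)\ge1,\ (x,p)\in X\}.
\]
Each $p\in\CC$ parametrizes a curve $\Gamma_p\subset X$. The \emph{closed} and \emph{open balls} of rate $q$ about $p$ are
\[
B(p,q)=\{p'\in\CC:v(p'-p)\ge q\},\qquad O(p,q)=\{p'\in\CC:v(p'-p)>q\}.
\]

For $B=B(p,q)$, let $\ZZ_B$ be the closure of $\{(u,w):u\ne0,\ (x,p+x^qw)\in X\}$ near $\{0\}\times V$. Let $Z_B\subset V$ be its fiber over $u=0$. Up to translation, $Z_B$ does not depend on the center $p$. It is the section $u=1$ of the tangent cone, for the weights $(1,nq)$, of the surface
\[
X_p=\{(u,w):(x,p+w)\in X\}.
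\]
So it is an algebraic curve. Its degree is at most $m$, since its points in a general hyperplane are limits of points in one fiber of a plane projection. By curve selection, its points are the \emph{residues} $x^{-q}(p'-p)|_{u=0}$ of the points $p'\in B$. They correspond to the open balls of rate $q$ in $B$.

For $q=1$ we have $B=\CC$, and $Z_\CC$ is the section $x=1$ of the tangent cone of $X$. For $q>1$, let $P_k=(x_k,p(x_k))\to0$ and let $L$ be the tangent line of $\Gamma_p$. Substituting $x=x_k+ax_k^q$ shows that
\begin{equation}\label{eq:limit}
x_k^{-q}(X-P_k)\longrightarrow L+Z_B\cong\C\times Z_B
\end{equation}
as closed subsets of $\C^N$.

\begin{definition}\label{def:plain}
A point $w_0\in Z_B$, or the open ball it represents, is \emph{plain} if near $(0,w_0)$ the surface $\ZZ_B$ is a union of holomorphic graphs $w=F_a(u,\sigma)$ through $(0,w_0)$, where $\sigma$ is a linear coordinate of $V$, and
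\[
F_a-F_b=u^{e_{ab}}G_{ab}\quad\text{with $G_{ab}$ nowhere zero, for }a\ne b .
\]
Otherwise it is \emph{special}. The graphs are the \emph{sheets}, and $v_{ab}=q+e_{ab}/n$ is the \emph{contact} of two sheets. We put $v_{aa}=\infty$.
\end{definition}

The condition says that the intersection of two sheets, as an analytic space, is a multiple of the divisor $u=0$. So any $\sigma$ which is non-zero on the tangent line of $Z_B$ may be used. For points $P,P'$ of $X$ with coordinates $(u,\sigma,a)$ and $(u',\sigma',b)$, with $u'/u$ close to $1$, we have
\begin{equation}\label{eq:distance}
|P-P'|\asymp|x-x'|+|x|^q|\sigma-\sigma'|+|x|^{v_{ab}},
\end{equation}
because $p+x^qF_a$ has bounded derivative in $x$. Rescaling the graphs once more gives two further facts. Every open ball inside a plain open ball is plain. For every closed ball $B'$ inside it, $Z_{B'}$ consists of lines parallel to the tangent of $Z_B$ at $w_0$.

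Let $O$ be the open ball given by $w_0\in Z_B$. Let $y$ be a linear form on $V$ which is constant on no component of $Z_B$. Then $u$ and $\eta=y(w-w_0)$ make the germ of $\ZZ_B$ at $(0,w_0)$ a finite cover of $(\C^2,0)$. Let $\dd_O\subset\C\{u,\eta\}$ be generated by the products $\prod_{a\ne b}\lambda(w_a-w_b)$ over the fibers of this local cover. Write $\dd_O=u^eJ$ with $J\not\subset(u)$, and let $\nu(O)$ be the order of $J|_{u=0}$.

\begin{lemma}\label{le:nu}
$\nu(O)=0$ if and only if $O$ is plain and $y$ is a local coordinate on $Z_B$ at $w_0$.
\end{lemma}

\begin{proof}
If $\nu(O)=0$, the product is a power of $u$ times a unit for general $\lambda$. The cover is then unramified off $u=0$, so it splits into graphs after enlarging $n$. Each factor $\lambda(w_a-w_b)$ is $u^{e_{ab}}$ times a unit. For general $\lambda$, the power $u^{e_{ab}}$ divides $w_a-w_b$. So $O$ is plain with $\sigma=y$. The converse is immediate.
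\end{proof}

\begin{lemma}\label{le:finite}
There is a finite set $S\subset\CC$ which meets every special open ball. For each $s\in\CC$ there is a finite union of lines through $0$ which contains $Z_{B(s,q)}$ for all but finitely many $q$.
\end{lemma}

\begin{proof}
Choose finitely many forms $y$, with each $(x,y)$ finite on the tangent cone, so that any $m$ non-zero vectors of $V$ lie outside the kernel of one of them. For each $y$ choose a basis of forms $\lambda$ on $V$ with $D_\lambda\ne0$. Let $S$ be the set of points of $\CC$ lying over the roots of these $D_\lambda$.

Let $O\subset B$ be an open ball missing $S$. Since $Z_B$ has at most $m$ components, one of the forms $y$ is constant on none of them. The local products $\prod\lambda(w_a-w_b)$ have no Puiseux root $\eta(u)\to0$, since $O$ would contain a point over it. So they are powers of $u$ times units. As above, the cover splits, and every coordinate of $w_a-w_b$ is a power of $u$ times a unit. Thus $O$ is plain.

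For the second statement, take a resolution of $X_s$ on which the ideals $(u)$ and $(w)$ are principal and their product defines a normal crossing divisor. The direction of $w$ extends holomorphically to this resolution. A point $p\ne s$ of $\CC$ gives a curve in $X_s$, which we lift. If the lift meets the divisor at a smooth point of a component $E$, then $v(p-s)$ depends only on $E$. Otherwise it passes through one of finitely many crossings, which fixes the limit direction of $p-s$.
\end{proof}

We enlarge $S$ so that it is non-empty and stable under conjugation. For a component $Z$ of $Z_B$, the set $Z^\circ$ of its plain points is cofinite, hence connected. So the set of sheets with its contacts is the same, up to isomorphism, at all points of $Z^\circ$. We denote it by $\Sigma_Z$.

\section{General projections and polar balls}\label{sec:general}

Call an admissible form $x$ \emph{general} if $\{x=0\}$ meets the projectivized tangent cone transversally, in lines which are plain for some other admissible form. By Lemma \ref{le:finite}, almost every $x$ is general.

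\begin{definition}\label{def:general}
The projection $\ell=(x,y)$ is \emph{general} if $x$ is general and the following hold for every closed ball $B$ meeting $S$.
\begin{enumerate}
\item $y$ vanishes on no asymptotic direction of $Z_B$, and on no tangent line of $Z_B$ at a residue of $S\cap B$.
\item The critical points of $y$ on the smooth part of $Z_B$ are non-degenerate. The form $y$ is injective on the set formed by these points and the residues of $S\cap B$.
\item At each critical point, $y(G_{ab})\ne0$ for all $a\ne b$.
\end{enumerate}
The open balls given by the critical points are the \emph{polar balls}.
\end{definition}

Polar balls miss $S$, so they are plain and pairwise disjoint. They play the role of the polar wedges of \cite{BNP}.

For a general $x$, almost every $y$ satisfies these conditions. Indeed, by Lemma \ref{le:finite}, condition (1) excludes finitely many hyperplanes, and (2) and (3) concern finitely many balls. Consider the pairs $(w,y)$ with $w$ plain and $y$ zero on the tangent at $w$. They form a manifold of dimension $\dim V$. Sard's theorem for its projection to the space of forms gives non-degeneracy. The pairs violating (3) form a subset of smaller dimension. Finally, as a function of $y$, the value of $y$ at a critical point or at a fixed point $w$ has differential $w$. So the values at two different points differ for almost all $y$. This is the computation behind \cite[Lemme 3.7]{BH}.

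Fix a general $\ell$ and put $\dd=\dd(X,\ell)$. Along the lines of the tangent cone in $\{x=0\}$, the map $\ell$ is a local isomorphism on the cone, and these lines are plain. Hence:
\begin{itemize}
\item[$(*)$] Over a cone $|x|\le\epsilon|y|$, the surface is locally a union of $m$ graphs with bounded derivatives, whose mutual distances are comparable to powers of $|y|$.
\end{itemize}
In particular $\dd$ is transverse.

\begin{lemma}\label{le:transverse}
\begin{enumerate}
\item If a closed ball $B$ lies in no polar ball, then $y$ vanishes on no asymptotic direction of $Z_B$.
\item Let $S^+$ consist of $S$ and one point of each polar ball. Then $v(y(p)-y(p'))=v(p-p')$ for $p,p'\in S^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we may assume that $B$ misses $S$. Let $B'$ be the smallest closed ball which contains $B$ and meets $S$. Then $B$ lies in the open ball of a plain, non-critical point of $Z_{B'}$. So $Z_B$ consists of lines parallel to the tangent at that point. For (2), the smallest closed ball containing $p$ and $p'$ meets $S$. In it, $p$ and $p'$ have distinct residues, each of which is critical or a residue of $S$. So $y$ separates them.
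\end{proof}

If $B$ has rate $q$ and meets $S$, then $\ZZ_B$ is a cover of a neighbourhood of $\{0\}\times\C$ of degree $d(B)=\sum_Z|\Sigma_Z|\deg Z$. Let $D_{\lambda,B}=\prod_{a\ne b}\lambda(x^q(w_a-w_b))$, the product being over the fibers of this cover. Looking at a general value of $\eta$, we see that the highest power of $x$ dividing all the $D_{\lambda,B}$ has exponent
\begin{equation}\label{eq:order}
e(B)=q\,d(B)(d(B)-1)+\sum_Z\deg Z\sum_{a\ne b\in\Sigma_Z}(v_{ab}-q).
\end{equation}

\begin{lemma}\label{le:ray}
Let $s\in S$.
\begin{enumerate}
\item $\nu(O(s,q))$ is the slope of $q'\mapsto e(B(s,q'))$ for $q'$ slightly larger than $q$.
\item There is $q_s\in\Q\cup\{\infty\}$, $q_s\ge1$, such that $O(s,q)$ is special exactly for $q<q_s$.
\item If $1<q_s<\infty$ and $B=B(s,q_s)$, then the functions $x^{-e(B)}D_{\lambda,B}|_{u=0}$ are not all constant.
\item If $q_s=\infty$, then $X$ is singular along $\Gamma_s$.
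\end{enumerate}
\end{lemma}

\begin{proof}
The degree of the cover attached to an open or closed ball about $s$ is the number of its points over $y(s)$, counted with multiplicity. Cut $[1,\infty)$ at the finitely many values $v(p-s)$ with $p$ over $y(s)$. If $q_1<q_2$ are the ends of one piece, then $O=O(s,q_1)$ has the same degree as all the balls about $s$ of intermediate rate, and as $B(s,q_2)$ if $q_2$ is finite. All these covers are therefore restrictions of that of $O$.

It follows that for $q_1<q\le q_2$, the number $e(B(s,q))$ is, up to a constant, the order of $\dd_O$ after the substitution $\eta=x^{q-q_1}\eta'$. As in Section \ref{sec:tree}, this function has right slope $\nu(O(s,q))$ for $q_1\le q<q_2$. Its left slope is the largest degree of the polynomials $x^{-e(B)}D_{\lambda,B}|_{u=0}$, where $B=B(s,q)$. This proves (1). It also shows that $q\mapsto\nu(O(s,q))$ is a right continuous step function with finitely many rational jumps. By Lemma \ref{le:nu} and Definition \ref{def:general}(1), it is positive exactly when $O(s,q)$ is special. This gives (2) and (3).

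If $q_s=\infty$, all these covers have degree at least $2$. So no general $(x,y)$ is a local isomorphism along $\Gamma_s$. Since $x$ has no critical point on the smooth part of $X$ off $\{x=0\}$, this gives (4).
\end{proof}

\begin{definition}
The \emph{decorated tree} $\TT$ of $X$ is the set of closed balls $B(s,q)$ with $s\in S$ and $q\le q_s$, ordered by inclusion. Each ball $B$ carries its rate and the list of triples $(\deg Z,r_Z,\Sigma_Z)$. Here $Z$ runs through the components of $Z_B$, and $r_Z$ is the number of critical points of $y$ on $Z^\circ$.
\end{definition}

By the Hurwitz formula on the normalization of $Z$,
\begin{equation}\label{eq:hurwitz}
r_Z=\deg Z-\chi(Z^\circ)-\sum_{w\in Z\smallsetminus Z^\circ}\mult_wZ .
\end{equation}
A closed ball which is not in $\TT$ lies in a plain open ball. So all the polar balls come from balls of $\TT$.

\begin{lemma}\label{le:polar}
Let $O$ be a polar ball, and let $\gamma_a(u)$ be the critical value of $\eta$ on its sheet $a$. Then $\gamma_a-\gamma_b$ is $u^{e_{ab}}$ times a unit, and
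$|\dd_O|\asymp|u|^e\prod_a|\eta-\gamma_a|$ for some $e$.
\end{lemma}

\begin{proof}
On the sheet $a$ write $\eta=f_a(u,\sigma)$. The function $f_a(0,\cdot)$ has a Morse point, and $f_a-f_b$ is $u^{e_{ab}}$ times a unit. The critical points of $f_a$ and $f_b$ differ by $O(u^{e_{ab}})$, which gives the first claim.

If two points $(\sigma,a)$ and $(\sigma',b)$, $a\ne b$, lie over the same $(u,\eta)$, then
\[
|u|^{e_{ab}}\asymp|f_a(u,\sigma')-\eta|\lesssim|\sigma-\sigma'| .
\]
So the distance between any two points of a fiber is $\asymp|\sigma-\sigma'|$. The two points $\sigma_a^\pm$ of the sheet $a$ satisfy $|\sigma_a^+-\sigma_a^-|^2\asymp|\eta-\gamma_a|$. A point $\sigma'$ of the sheet $b$ satisfies
$|\sigma'-\sigma_a^+||\sigma'-\sigma_a^-|\asymp|f_a(u,\sigma')-\eta|\asymp|u|^{e_{ab}}$. Multiply these estimates.
\end{proof}

\begin{proposition}\label{prop:type}
The decorated tree determines the type of $\dd$.
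\end{proposition}

\begin{proof}
The order of $\dd$ is $e(\CC)$, which is given by \eqref{eq:order}.

Let $\Omega$ be a disc of rate $q$ which is not strictly contained in the image of a polar ball. By Lemma \ref{le:transverse}(1), each open ball $O$ of rate $q$ over $\Omega$ defines a finite local cover, and together these covers contain all $m$ points of a fiber. Two points from different balls $O(p,q)$ and $O(p',q)$ are at distance $\asymp|x|^{v(p-p')}$. So \eqref{eq:norm} gives $|\dd|\asymp|u|^e\prod_O|\dd_O|$ near $(u,\eta)=0$, for some $e$. Hence the mass of $\Omega$ is $\sum_O\nu(O)$.

By Lemma \ref{le:nu}, $\nu(O)>0$ exactly when $O$ is special or polar. Such a ball meets $S^+$. By Lemma \ref{le:transverse}(2), the map $O\mapsto y(O)$ therefore preserves and reflects inclusions among these balls. In particular it is injective, and none of the images is strictly contained in the image of a polar ball.

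The carrousel tree is thus made of two parts. The first consists of the images of the special balls. These balls are the unions $\bigcup_{q'>q}B(s,q')$ of chains of $\TT$, and their masses are given by Lemma \ref{le:ray}(1) and \eqref{eq:order}. The second consists of the discs of positive mass contained in the images of polar balls. For each $B\in\TT$ and each component $Z$ of $Z_B$ there are $r_Z$ polar balls. By Lemma \ref{le:polar}, each contributes the tree of $|\Sigma_Z|$ simple roots with mutual contacts $v_{ab}$.
\end{proof}

We end Part 2 with a way of recognizing polar balls by lifting paths. An \emph{arc} is a subanalytic germ $p\colon(0,\epsilon)\to X\smallsetminus\{0\}$ with $p(\tau)\to0$ as $\tau\to0$. It is given by convergent Puiseux series. So it is either tangent to $\{x=0\}$, or runs along the curve of a point of $\CC$. We call it \emph{polar} if that point lies in a polar ball.

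\begin{lemma}\label{le:lift}
\begin{enumerate}
\item Let $p$ be an arc which is not polar, and let $r>0$ be rational. If $A_\tau\subset X$ are connected sets containing $p(\tau)$ and $\diam\ell(A_\tau)\lesssim|p(\tau)|^r$, then $\diam A_\tau\lesssim|p(\tau)|^r$.
\item Let $\Delta$ be a plane curve containing the zeros of $\dd$, and let $p$ be a polar arc with $\ell(p)$ outside $\Delta$. Then for some rational $r>0$ there are loops in $\C^2\smallsetminus\Delta$, of diameter $\lesssim|p|^r$, whose lifts join $p$ to an arc $p^+$ with $|p-p^+|\gg|p|^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $r\le1$ use $|P|\lesssim|\ell(P)|$ on $X$. For $r>1$ and $p$ tangent to $\{x=0\}$ use $(*)$. In the remaining case rescale at rate $r$. By Lemma \ref{le:transverse}(1), $\ell$ is proper on the limit \eqref{eq:limit}. So a sufficiently large sphere eventually misses the rescaled sets $A_\tau$, whose projections are bounded. Being connected, they stay inside it.

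(2) Suppose that $p$ lies on the sheet $a$ of a polar ball of rate $q$. Keep $x$ fixed and let $\eta$ go once around $\gamma_a$, avoiding $\Delta$. The loop can be taken of diameter $\asymp|x|^q|\eta-\gamma_a|$. The ends of its lift are at distance $\asymp|x|^q|\eta-\gamma_a|^{1/2}$, and $\eta-\gamma_a\to0$.
\end{proof}

\section*{\bf Part 3: The discriminant ideal from Lipschitz geometry}

We use the following result of Fern\'andez de Bobadilla, Fernandes and Sampaio.

\begin{theorem}[\cite{FFS}]\label{th:FFS}
Bilipschitz homeomorphic complex surface germs have the same multiplicity. Bilipschitz homeomorphic complex affine algebraic surfaces have the same degree.
\end{theorem}

We also use the rescaling argument of \cite{Sa}. If two sequences of pointed closed sets converge and are uniformly bilipschitz homeomorphic, then by Arzel\`a--Ascoli a subsequence of the homeomorphisms converges to a bilipschitz homeomorphism of the limits. We pass to subsequences without comment. Throughout Part 3, $h\colon(X,0)\to(X',0)$ is a bilipschitz homeomorphism. Both germs carry general projections, and the objects attached to $X'$ are primed.

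\section{Detecting the special balls}

Define a Lipschitz function on $X$ by
\[
\rho(P)=\min\Bigl(|P|,\ \min_{s\in S}\bigl(\dist(P,\Gamma_s)+|P|^{q_s}\bigr)\Bigr).
\]
Along $\Gamma_p$ we have $\rho\asymp|x|^{q_p}$, where $q_p=\max_s\min(v(p-s),q_s)$. The ball $O(p,q)$ is special exactly for $q<q_p$. We first show that $X$ is flat at scales below $\rho$.

\begin{lemma}\label{le:flat}
There is $\Lambda$ such that each $P$ near $0$ with $\rho(P)>0$ has the following property. In the euclidean ball of radius $\rho(P)/\Lambda$ about $P$, the surface is smooth and some linear map $\C^N\to\C^2$ of norm $1$ is a local isomorphism on it. Any two local inverses $f,g$ with values in this ball satisfy
\[
|df|\le\Lambda,\qquad|df-dg|\le\Lambda|f-g|/\rho(P).
\]
\end{lemma}

\begin{proof}
The property is subanalytic in $(P,1/\Lambda)$ and becomes weaker as $\Lambda$ grows. By curve selection it suffices to find a $\Lambda$ for each arc. If the arc runs along $\Gamma_p$, then $O(p,q_p)$ is plain. Use the projection $(x,\sigma)$ of Definition \ref{def:plain}. The sheets have bounded derivatives, and the difference $x^{v_{ab}}G_{ab}$ of two sheets has derivative $O(|x|^{v_{ab}-q_p})$. If the arc is tangent to $\{x=0\}$, then $\rho\asymp|P|$. The same argument then applies at rate $1$ with another admissible form.
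\end{proof}

\begin{proposition}\label{prop:rho}
$\rho'\circ h\asymp\rho$.
\end{proposition}

\begin{proof}
Otherwise, by symmetry, there are $P_k\to0$ with $\rho'(h(P_k))>0$ and $\rho(P_k)\ll\rho'(h(P_k))$. Then $\rho(P_k)\ll|P_k|$. So the minimum defining $\rho(P_k)$ is attained by the term of some $s$ with $q_s>1$. If $q_s$ is finite and $Z_{B(s,q_s)}$ has a special point, then $B(s,q_s)$ contains some $\tilde s\in S$ with $q_{\tilde s}>q_s$. The term of $\tilde s$ is then $\lesssim$ that of $s$. So we may assume that $q_s=\infty$, or that all the points of $Z_B$ are plain, where $B=B(s,q_s)$. Since $\rho'\circ h$ is Lipschitz, we may also move $P_k$ onto $\Gamma_s$.

If $q_s=\infty$, then $h$ sends the singular point $P_k$ to a smooth point, by Lemmas \ref{le:ray}(4) and \ref{le:flat}. This contradicts Theorem \ref{th:FFS}.

Otherwise rescale both surfaces, at $P_k$ and $h(P_k)$, by the factor $|P_k|^{-q_s}$. We have $|P_k|^{q_s}\ll\rho'(h(P_k))$. By Lemma \ref{le:flat} and Cauchy's estimates, the rescaled $X'$ consists on bounded sets of disjoint graphs which converge to affine planes. By the second inequality of that lemma, the vertical distance between two of the graphs varies on a bounded set by a factor tending to $1$.

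For each component $Z$ of the smooth curve $Z_B$, the surface $\C\times Z$ is bilipschitz homeomorphic to a connected component of this limit, which is a plane. By Theorem \ref{th:FFS}, $Z$ is a line. The sheets of $\ZZ_B$ therefore extend to graphs $w=F_a(u,\eta)$ over a neighbourhood of $\{0\}\times\C$. We have $F_a-F_b=u^{e_{ab}}G_{ab}$, where $e_{ab}\ge0$ and $G_{ab}(0,\cdot)$ is entire and nowhere zero.

Apply $h$ and $h^{-1}$ to larger and larger connected pieces of the graphs. We see that $h$ matches the sheets of $X$ with those of $X'$. All the sheets are uniformly Lipschitz graphs, so the distance from a point to another sheet is comparable to the vertical distance. Hence $|G_{ab}(0,\eta)|\le C|G_{ab}(0,0)|$ with $C$ independent of $\eta$. By Liouville's theorem all the $G_{ab}(0,\cdot)$ are constant. This contradicts Lemma \ref{le:ray}(3).
\end{proof}

\section{Proof of Theorem \ref{th:invariant}}\label{sec:invariant}

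By Proposition \ref{prop:type} it suffices to show that $\TT$ and $\TT'$ are isomorphic.

\subsection*{The underlying trees}
Take positive numbers $\tau_k\to0$. The maps $h(\tau_k\,\cdot)/\tau_k$ converge to a bilipschitz homeomorphism $h_0$ of the tangent cones. Away from $0$, the limit of $\rho(\tau_k\,\cdot)/\tau_k$ vanishes exactly on the \emph{special lines}, those given by the special points of $Z_\CC$. By Proposition \ref{prop:rho}, $h_0$ matches the special lines of the two cones.

Let $L$ be a special line, and let $A$ be its point with $x=1$. Work in balls of radius $\epsilon\tau_k$ about $\tau_kA$ and $\tau_kh_0(A)$, with a fixed determination of $u$ in each. For $q>1$, consider there the branches of the curves $\Gamma_s$ tangent to $L$ with $q_s\ge q$. The condition $\rho\lesssim\tau_k^q$ describes the points within $O(\tau_k^q)$ of these branches. Two branches stay within $O(\tau_k^q)$ of each other if they define the same ball $B(s,q)$. Otherwise their distance is $\gg\tau_k^q$.

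The same description holds in $X'$. By Proposition \ref{prop:rho} and the connectedness of a branch, $h$ sends the branches of one ball $B$ to within $O(\tau_k^q)$ of the branches of a single ball $B'$ of rate $q$. The same argument for $h^{-1}$ gives an inverse to the map $B\mapsto B'$. Doing this for every $L$, and sending $\CC$ to $\CC'$, we obtain a bijection $\TT\to\TT'$ which preserves rates and inclusions.

\subsection*{The decorations}
Let $B\in\TT$ have rate $q>1$. Rescaling by $\tau_k^{-q}$ and using \eqref{eq:limit}, we obtain a bilipschitz homeomorphism $\C\times Z_B\to\C\times Z_{B'}$. It preserves the lines over the special points, since these form the zero set of the limit of $\rho/\tau_k^q$. So it maps each $\C\times Z^\circ$ onto some $\C\times Z'^\circ$, and $\chi(Z^\circ)=\chi(Z'^\circ)$. By Theorem \ref{th:FFS}, the curves $Z$ and $Z'$ have the same degree and the same multiplicities at special points. Hence $r_Z=r_{Z'}$ by \eqref{eq:hurwitz}.

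Near a point of $\C\times Z^\circ$ and near its image, the rescaled surfaces consist of disjoint connected sheets. Both $h$ and $h^{-1}$ send small pieces of sheets into sheets, so $h$ induces a bijection $\Sigma_Z\to\Sigma_{Z'}$. It preserves contacts by \eqref{eq:distance}.

For $B=\CC$ we argue in the same way with $h_0$. The degree of $Z$ and its multiplicities are now the multiplicities of the corresponding component of the tangent cone, at $0$ and along the special lines. It remains to compare Euler characteristics. Let $\widehat Z$ be $Z^\circ$ together with its $\deg Z$ points at infinity. The component, with $0$ and the special lines removed, is a $\C^*$-bundle over $\widehat Z$. If $Z$ has no special point, this bundle has non-zero degree and its first Betti number is $b_1(\widehat Z)$. Otherwise it is trivial and its first Betti number is $b_1(\widehat Z)+1$. So $\chi(Z^\circ)=\chi(\widehat Z)-\deg Z$ is preserved. \qed

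\section*{\bf Part 4: Constant type implies Lipschitz triviality}

\section{Moving the plane and lifting the motion}

In this section and the next we prove the following form of (1)$\Rightarrow$(4).

\begin{proposition}\label{prop:trivial}
Let $\XX$ be a family of surfaces. Suppose that the discriminant ideals of general projections of $X_t$ and $X_0$ have the same type for all $t$ in a Zariski dense set $T$. Then condition {\rm(4)} of Theorem \ref{th:main} holds.
\end{proposition}

Replace $T$ by a countable subset with the same closure. Choose $x$, and then $y$, so that $\ell=(x,y)$ is general for $X_0$ and for all $X_t$ with $t\in T$. We take $Y$ to be a polydisc, which we shrink when necessary. Since the special fiber is generically reduced, $\XX\to\C^2\times Y$ is a branched cover of degree $m=\mult X_0$. Its products $D_\lambda$ generate an ideal $\dd\subset\C\{x,y,t\}$ satisfying \eqref{eq:norm}.

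\begin{lemma}\label{le:mult}
For small $t\in T$ we have $\mult X_t=m$, and therefore $\dd_t=\dd(X_t,\ell)$.
\end{lemma}

\begin{proof}
Restrict the cover to a general line $y=cx$, and map it to a plane by $(x,\lambda)$ with $\lambda$ general. We obtain a family of plane curves $\prod_a(\zeta-\lambda(P_a))=0$. For $t\in T\cup\{0\}$ the germ at the origin is reduced, of multiplicity $m_t=\mult X_t$, and its discriminant has order $\ord\dd(X_t,\ell)$. By Teissier's formula \cite[II.1.2]{T}, this order is the Milnor number plus $m_t-1$. Both terms are upper semicontinuous and their sum is constant.
\end{proof}

Proposition \ref{prop:puiseux} now provides series $c_i(x,t)$. Let $\Delta_t$ be the union of their graphs. The cover is unramified outside $\Delta=\bigcup_t\Delta_t\times\{t\}$.

\subsection*{Wedges}
Consider a polar ball of $X_0$, of rate $q$. Each of its sheets $a$ has a curve of critical points. By Lemma \ref{le:polar}, this curve projects to the graph of one of the series $c_i(x,0)$, which we call $c_a(x,0)$. Let $\bar c$ be the mean of the $c_a$, and put
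\[
\eta=x^{-q}\bigl(y-\bar c(x,t)\bigr),\qquad\gamma_a(u,t)=x^{-q}(c_a-\bar c).
\]
By Proposition \ref{prop:puiseux}(1), $\gamma_a$ is holomorphic and vanishes at $u=0$. For small $\delta$, the \emph{wedge} of size $\delta$ is the part of these sheets over $|\eta|\le\delta$. Let $W(\delta)\subset X_0$ be the union of the wedges of all the polar balls.

Fix $\delta$ so small that the sheets are defined over $|\eta|\le8\delta$, and that for each $u$ the discs $|\eta|\le8\delta$ of different polar balls are disjoint. This is possible by Lemma \ref{le:transverse}(2). We may also assume that the only $c_i$ in such a disc are those along which $\eta\to0$. One more smallness condition on $\delta$, depending only on $X_0$, appears in Section \ref{sec:wedges}.

\subsection*{The motion of the plane}
Put $\theta_i=c_i(x,t)-c_i(x,0)$ and $d_i=|y-c_i(x,0)|$. Following Whitney \cite{W}, define
\[
\theta=\sum_i\omega_i\theta_i,\qquad\omega_i=d_i^{-2}\Big/\sum_jd_j^{-2}.
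\]
This function is invariant under conjugation and holomorphic in $t$. It extends continuously by $\theta_i$ on the graph of $c_i(x,0)$. Suppose that $d_i$ is the smallest of the $d_j$. Then, for gradients in $(x,y)$,
\[
|\nabla\theta_j|\lesssim|t|,\qquad|\nabla\omega_j|\lesssim\omega_j/d_i\le d_i/d_j^2,\qquad|\theta_j-\theta_i|\lesssim|t|\,d_j .
\]
The last estimate comes from Proposition \ref{prop:puiseux}(1). Since $\theta=\theta_i+\sum_j\omega_j(\theta_j-\theta_i)$, the function $\theta$ is Lipschitz in $(x,y)$ with constant $O(|t|)$.

Near each polar ball we adjust $\theta$. Put $\bar\theta=\bar c(x,t)-\bar c(x,0)$, and replace $\theta$ by $\theta+\kappa(|\eta|)(\bar\theta-\theta)$. Here $\eta$ is taken at $t=0$, and $\kappa$ is piecewise linear, equal to $1$ on $[\delta,4\delta]$ and supported in $[\delta/2,8\delta]$. On this support we have $|\bar\theta-\theta|\lesssim|t||x|^q$, so the Lipschitz bound persists.

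The map $\phi_t(x,y)=(x,y+\theta)$ is then a bilipschitz homeomorphism taking $c_i(x,0)$ to $c_i(x,t)$. By Proposition \ref{prop:puiseux}(2),
\begin{equation}\label{eq:ideal}
|\dd_t|\circ\phi_t\asymp|\dd_0| .
\end{equation}
Lift $\phi_t$, starting from the identity, to
\[
\Phi_t\colon X_0\smallsetminus\ell^{-1}(\Delta_0)\longrightarrow X_t\smallsetminus\ell^{-1}(\Delta_t).
\]
This lift is holomorphic in $t$. It is subanalytic, since its graph is a union of components of a subanalytic covering space.

\subsection*{Estimates outside the wedges}
The next lemma lets us pass from $t\in T$ to estimates which are uniform in $t$.

\begin{lemma}\label{le:hadamard}
Let $f(\tau,t)$ be a bounded subanalytic map on $(0,\epsilon)\times Y$, holomorphic in $t$, with $f(\tau,0)\ne0$. Then for some $e\in\Q$, as $\tau\to0$, the maps $\tau^{-e}f$ converge locally uniformly to a holomorphic map which is not identically zero.
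\end{lemma}

\begin{proof}
The order $e(r)$ in $\tau$ of $\max_{|t|\le r}|f(\tau,t)|$ is rational. By the three circles theorem it is concave in $\log r$, hence continuous, hence constant. So $\tau^{-e}f$ is locally bounded. It has pointwise limits because it is subanalytic. Vitali's theorem gives locally uniform convergence, and the limit is non-zero by the choice of $e$.
\end{proof}

\begin{lemma}\label{le:outside}
After shrinking $Y$, there is $C$ such that $|\Phi_t(P)-\Phi_t(P')|\le C|P-P'|$ for all $t$ and all $P,P'$ near $0$ with $P\notin W(\delta)$.
\end{lemma}

\begin{proof}
All arcs below avoid $\ell^{-1}(\Delta_0)$.

First let $p_1,\dots,p_m$ be the arcs over one arc of the plane. By Lemma \ref{le:hadamard}, the order of $\Phi_t(p_a)-\Phi_t(p_b)$ takes its least value for general $t$. By \eqref{eq:norm} and \eqref{eq:ideal}, the sum of these orders is independent of $t$. So each of them is, and for every $t$
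\begin{equation}\label{eq:vertical}
|\Phi_t(p_a)-\Phi_t(p_b)|\asymp|p_a-p_b| .
\end{equation}

Next let $t\in T$, and let $p$ be an arc of $X_0$ which is not polar. We claim that $\Phi_t(p)$ is not polar in $X_t$. Otherwise take the loops of Lemma \ref{le:lift}(2) and pull them back by $\phi_t$. This preserves the order of their diameters. By \eqref{eq:vertical} it also preserves the order of the distance between the ends of their lifts. That contradicts Lemma \ref{le:lift}(1) for $p$.

Now let $p'$ be any other arc. Join $\ell(p)$ to $\ell(p')$ by paths avoiding $\Delta_0$, of diameter at most $2|\ell(p)-\ell(p')|$, and lift them from $p$. Along some sequence $\tau\to0$, the lifts end on a fixed arc $p''$ over $\ell(p')$. Lemma \ref{le:lift}(1), applied in $X_0$ and in $X_t$, gives
\[
|p-p''|+|\Phi_t(p)-\Phi_t(p'')|\lesssim|\ell(p)-\ell(p')| .
\]
So $|p''-p'|\lesssim|p-p'|$. With \eqref{eq:vertical} for $p''$ and $p'$, we get $|\Phi_t(p)-\Phi_t(p')|\lesssim|p-p'|$.

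Suppose the lemma were false on a smaller closed polydisc. Curve selection would give arcs $p,p'$, with $p$ outside $W(\delta)$ and hence not polar, such that $\max_t|\Phi_t(p)-\Phi_t(p')|\gg|p-p'|$. By Lemma \ref{le:hadamard}, the same would hold for each fixed $t$ outside a proper analytic set. Some such $t$ lies in $T$, a contradiction.
\end{proof}

In particular $\Phi_t$ extends continuously to the closure of $X_0\smallsetminus W(\delta)$. The extension is holomorphic in $t$. It fixes $0$ for $t\in T$, and hence for all $t$.

\section{The polar wedges and the end of the proof}\label{sec:wedges}

Inside a wedge, vertical distances do not control the metric. The sheets $\eta=\sigma^2$ and $\eta=\sigma^2+\epsilon$ are at distance $|\epsilon|$, but near $\eta=0$ their vertical distance is $|\epsilon|^{1/2}$. So we replace $\Phi_t$ there by a map which does not respect $\ell$.

Fix a general linear form $\lambda$. Near each critical point it gives a coordinate $\sigma$ on $Z_B$, centered at that point. There $\eta$ is a non-zero multiple of $\sigma^2+O(\sigma^3)$. So if $\delta$ was chosen small, there is a closed round disc $D$ in the $\sigma$-plane which lies in $\{|\eta|<4\delta\}$ and contains $\{|\eta|\le3\delta\}$ in its interior.

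\begin{lemma}\label{le:wedge}
For each polar ball of $X_0$ there is $\pi\in x\,\C\{u,t\}\otimes V$ with the following property, for small $t$. In the coordinates $P=(x,\pi+x^qw)$ and $\sigma=\lambda(w)$, the closure of the image under $\Phi_t$ of the sheet $a$ is, over a neighbourhood of $D$, a holomorphic graph $w=F_a(u,\sigma,t)$. Moreover $F_a-F_b=O(|x|^{v_{ab}-q})$ on $D$. The choice of $\pi$ commutes with conjugation.
\end{lemma}

\begin{proof}
In the coordinate $\eta$, the map $\phi_t$ is the identity on $\delta\le|\eta|\le4\delta$. So it trivializes over $Y$ the complement of $\Delta$ in $\{u\ne0,\ |\eta|\le4\delta\}$. The images of the sheet $a$ form a double cover of this set. At $t=0$ it is isomorphic to the cover $\xi^2=\eta-\gamma_a$, by the Morse lemma. Hence the two covers are isomorphic over the whole set. The point $P$ thus becomes a bounded holomorphic function of $(u,\xi,t)$, and it extends across $u=0$ and across the preimage of $\Delta$.

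For fixed $(u,t)$, the part of all the sheets over $|\eta|=4\delta$ has diameter $O(|x|^q)$ and lies within $O(|x|)$ of the origin, by Lemma \ref{le:outside}. By the maximum principle the same holds over $|\eta|\le4\delta$. Let $(x,\pi)$ be the mean of the points $\xi=0$ of the sheets. Then $w$ is holomorphic in $(u,\xi,t)$. At $u=t=0$ the map $\xi\mapsto\sigma$ is an isomorphism onto a neighbourhood of $D$. This gives the graphs $F_a$.

A point of the graph $F_a$ over $\partial D$ is $\Phi_t(P)$ for some $P\notin W(\delta)$. The sheet $b$ of $X_0$ has a point with the same $u$ within $O(|x|^{v_{ab}})$ of $P$. So Lemma \ref{le:outside} bounds $F_a-F_b$ on $\partial D$, and the maximum principle bounds it on $D$.
\end{proof}

In the coordinates $(u,\sigma,a)$, the estimate \eqref{eq:distance} therefore holds on $X_0$, and its upper bound holds on $X_t$ uniformly in $t$.

\begin{proof}[Proof of Proposition \ref{prop:trivial}]
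Let $\beta$ be $0$ on $[0,\delta]$, $1$ on $[2\delta,\infty)$, and linear in between. For $P=(u,\sigma,a)$ in $W(3\delta)$, let $\sigma_t$ be the $\sigma$-coordinate of $\Phi_t(P)$. Define $\Psi_t(P)\in X_t$ by
\begin{equation}\label{eq:psi}
\Psi_t(u,\sigma,a)=\bigl(u,\ \sigma+\beta(|\eta|)(\sigma_t-\sigma),\ a\bigr).
\end{equation}
This formula is compatible with conjugation, and it agrees with $\Phi_t$ for $|\eta|\ge2\delta$. Put $\Psi_t=\Phi_t$ outside $W(2\delta)$. Then $\Psi$ is subanalytic and holomorphic in $t$, with $\Psi_0=\mathrm{id}$ and $\Psi_t(0)=0$. For fixed $u$ and $a$, the map $\Psi_t$ agrees with $\Phi_t$ on the boundary of the disc $|\eta|\le2\delta$. So the image of this disc covers the corresponding disc of $X_t$. Hence $\Psi$ maps $X_0\times Y$ onto a neighbourhood of $0$ in $\XX$.

\smallskip\emph{The Lipschitz bound.} We claim that
\begin{equation}\label{eq:lipschitz}
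|\Psi_t(P)-\Psi_t(P')|\le C|P-P'|
\end{equation}
uniformly in $t$. Suppose first that $P$ lies in a wedge of rate $q$ and size $2\delta$, and that $|P-P'|\le\epsilon|x|^q$ for a small constant $\epsilon$. Then $P'$ lies in the same wedge enlarged to size $3\delta$. The increments of $\sigma$ and of $\beta(|\eta|)$ from $P$ to $P'$ are $\lesssim|P-P'|/|x|^q$. By Lemma \ref{le:outside}, so is the increment of $\sigma_t$, unless $\beta$ vanishes at both points. Since $\sigma_t$ is bounded, \eqref{eq:distance} gives the claim.

Suppose next that this case does not apply, even after exchanging $P$ and $P'$. Replace each point which lies in $W(2\delta)$ by a point of the same sheet with the same $u$ and $|\eta|=2\delta$. This moves the point and its image by $O(|x|^q)\lesssim|P-P'|$. Now apply Lemma \ref{le:outside}.

Cauchy's estimates in $t$ turn \eqref{eq:lipschitz} into \eqref{eq:mixed} on a smaller polydisc.

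\smallskip\emph{Ambient extension.} By \eqref{eq:mixed} and $\Psi_t(0)=0$, the map $H(P,t)=\Psi_t(P)-P$ has an arbitrarily small Lipschitz constant $\epsilon$ on a small compact subanalytic neighbourhood $U$ of $0$ in $X_0\times Y$. Extend each real coordinate $H_j$ by the formula $\inf_{Q\in U}(H_j(Q)+\epsilon|\cdot-Q|)$. The extension $\widetilde H$ is subanalytic and $\sqrt{2N}\epsilon$-Lipschitz. So $(P,t)\mapsto(P+\widetilde H(P,t),t)$ is a subanalytic bilipschitz homeomorphism of the ambient space which extends $\Psi$.

\smallskip\emph{Semi-analyticity.} We use \L ojasiewicz's form of the Tarski--Seidenberg theorem \cite[Theorem 2.2]{BM}: eliminating variables which occur polynomially, with analytic coefficients, gives a semi-analytic set. Holomorphic functions of $(u,y,t)$ are polynomials in $u$ over $\C\{x,y,t\}$. Also, $\XX$ is defined by equations which are polynomial in the coordinates other than $(x,y,t)$.

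Let $E$ be the set of triples $(P,t,Q)$ with $P\in X_0$, $Q\in X_t$ and $x(Q)=x(P)$ which satisfy one of two conditions. The first is $\ell(Q)=\phi_t(\ell(P))$. The second is that, for some $u$ and some polar ball, we have $|\eta|\le2\delta$ and $\sigma(Q)$ is given by \eqref{eq:psi}, where $\sigma_t$ is the coordinate of some point of $X_t$ over $(x,y+\bar\theta)$. By the remarks above, $E$ is semi-analytic. It has finite fibers over $X_0\times Y$ and contains the graph of $\Psi$.

Outside a semi-analytic subset of smaller dimension, $E$ is a manifold which projects to $X_0\times Y$ by a local homeomorphism. The graph meets this manifold in an open and closed subset, and is the closure of that subset. Components and closures of semi-analytic sets are semi-analytic, so the graph is semi-analytic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Clearly (4)$\Rightarrow$(3)$\Rightarrow$(2). Theorem \ref{th:invariant} gives (2)$\Rightarrow$(1), and Proposition \ref{prop:trivial} gives (1)$\Rightarrow$(4).
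\end{proof}

\begin{remark}\label{rk:zariski}
The proof shows that (1) and (2) need only be checked on a Zariski dense set of parameters. Suppose that $N=3$ and that the family is Zariski equisingular for generic linear projections. We can choose one of these which is general for $X_0$ and for a countable dense set of fibers, so (1) holds. Conversely, (1) implies the constancy of the multiplicity of $X_t$, of the order of its discriminant, of the number of distinct roots of this discriminant, and of the sum of their contacts. These data make up the multiplicity sequence of \cite{PP2}. By the main theorem of that paper, its constancy is equivalent to generic Zariski equisingularity.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:all}]
We may assume $\dim X_0>0$. By flatness, $\XX$ is reduced and has depth at least $\dim Y+1$. So $\XX=\mathfrak S\cup\mathfrak G$, where $\mathfrak S$ and $\mathfrak G$ are empty or have pure dimensions $\dim Y+2$ and $\dim Y+1$. The reduced germ $X_0$ is Cohen--Macaulay off the origin, and so is $\XX$ at those points. Hence $\mathfrak S\cap\mathfrak G$ is finite over $Y$. The fibers $\mathfrak S_t$ and $\mathfrak G_t$ are therefore the surface part and the curve part of $X_t$.

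Now $(\mathfrak S\times\{0\})\cup(\mathfrak G\times\C)$ is a family of surfaces in $\C^{N+1}$. Its Lipschitz geometry is constant, because a homeomorphism $X_0\to X_t$ preserves the two parts. Let $\Psi$ be the trivialization constructed above. It preserves irreducible components, since general leaves stay in the unramified part of the cover. Restrict it to $X_0\times\{0\}$ and project to $\C^N$. We obtain maps $X_0\to X_t$ which satisfy \eqref{eq:mixed} and send $\mathfrak S_0$ onto $\mathfrak S_t$.

These maps also send $\mathfrak G_0$ onto $\mathfrak G_t$. Indeed, let $Q\in\mathfrak G_t$. The last coordinate of $\Psi_t^{-1}(Q,\zeta)$ differs from $\zeta$ by a contraction of the disc $|\zeta|\le|Q|$, so it vanishes for some $\zeta$. The ambient extension is obtained as before.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}[The discriminant curve is not enough]
Put $a=y(y-tx)$, $b=x^3$ and $c=x^5+y^5$. Define $X_t\subset\C^4$ by
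\[
z^2=bz-aw,\qquad zw=-ac,\qquad w^2=c(z-b).
\]
This is a triple cover of the plane, as in \cite{M}. Its ring is free over $\C\{x,y,t\}$ with basis $1,z,w$. For $\ell=(x,y)$ and $\lambda=\lambda_1z+\lambda_2w$, we have up to sign
\[
D_\lambda=\Theta\cdot(a\lambda_1^3+b\lambda_1^2\lambda_2+c\lambda_2^3)^2,\qquad\Theta=c\,(4b^3+27a^2c),
\]
where $\Theta$ is the discriminant of the cover. At $t=0$ and $x=1$ we have $\Theta=(1+y^5)(4+27y^4+27y^9)$, which has $14$ simple non-zero roots. So for small $t$ the surface $X_t$ is smooth off the origin. It is Cohen--Macaulay, hence normal.

The equations are homogeneous for the weights $(1,1,3,4)$. After a linear change in the target, the $\C^*$-action deforms any general projection to $(x,y)$, and it rescales the discriminant curve by homotheties. So the general discriminant curve has tangent cone $\Theta=0$. It is an ordinary $14$-fold point for every small $t$.

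The tangent cone of $X_t$ is the plane $z=w=0$, and the terms of lowest order of the $D_\lambda$ are multiples of $\Theta a^2$. By Lemma \ref{le:nu}, the special lines are given by $\Theta a=0$. There are $16$ of them for $t\ne0$ and $15$ for $t=0$. By Section \ref{sec:invariant}, the Lipschitz geometry is not constant.
\end{example}

\begin{example}[The projection to $\C^3$ is not sufficient]
Let $X_t\subset\C^2\times\C^3$ be the union of the graphs of $0$ and $(y,tx^2,x^3)$. Its generic projection to $\C^3$ is a pair of transverse smooth surfaces, so the projected family is analytically trivial. The distance from a point of one component of $X_t\smallsetminus\{0\}$ to the other is $\asymp|y|+|x|^2$ for $t\ne0$, and $\asymp|y|+|x|^3$ for $t=0$. It is $\gtrsim|P|^2$ in the first case only. So the Lipschitz geometry is not constant.
\end{example}

\begin{example}[The projection to $\C^3$ is not necessary]
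Put $f=(x^3,y^3)$ and $g=(y^4,0)$. Let $X_t\subset\C^2\times\C^2$ be the union of the graphs of $0$, $f$ and $2f+tg$. All three differences have norm $\asymp|(x,y)|^3$. So the map which preserves $(x,y)$ and each graph is a bilipschitz trivialization.

In suitable linear coordinates, a generic projection to $\C^3$ consists of the graphs of $0$, $\lambda f$ and $2\lambda f+t\lambda g$, up to terms of order $5$. Up to terms of order $5$, its discriminant curve is the union of the three curves $\lambda f+\alpha\lambda g=0$ with $\alpha=0$, $t/2$ and $t$. For $t\ne0$ there are nine smooth branches, and tangent branches have contact $2$. For $t=0$, tangent branches coincide or have contact at least $3$. So the projected family is not Zariski equisingular. This is why Theorem \ref{th:main} uses the integral closure of $\dd$ and not the topological type of a general $D_\lambda$.
\end{example}

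\end{document}
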